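\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{cor}{Corollary}
\theoremstyle{definition}
\newtheorem{defin}{Definition}
\newcommand{\E}{\mathbb{E}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Lev}{\mathcal{L}}

\begin{document}

UDC 517.518.4

\begin{center}
{\bf On the density of spectra of uniform convergence.\\[5mm]}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

{\bf Key words}: spectrum of uniform convergence, thin set, basic sequence, Walsh system, discrete Hilbert transform.

{\bf Abstract}: We prove that a spectrum of uniform convergence has at most $N^{o(1)}$ elements in $[-N,N]$. This answers in the negative the question, going back to Ul'yanov, whether such a spectrum can have power density. The result holds for every ordering of the spectrum, and for the Walsh system as well. In the opposite direction, we construct a spectrum of uniform convergence with at least $\exp\big(c(\log N/\log\log N)^{1/3}\big)$ elements in $[1,N]$.

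\section{Introduction}

Let $\T=\mathbb{R}/\mathbb{Z}$ and $e_n(x)=e^{2\pi inx}$. For $\Lambda\subset\mathbb{Z}$, let $C_\Lambda$ be the space of continuous functions on $\T$ whose Fourier coefficients vanish outside $\Lambda$. The set $\Lambda$ is a {\it spectrum of uniform convergence}, or a {\it UC set}, if the sums $S_Nf=\sum_{|n|\le N}\hat f(n)e_n$ converge uniformly for every $f\in C_\Lambda$. By du Bois-Reymond's example, $\mathbb{Z}$ is not a UC set. By Sidon's theorem, every Hadamard lacunary sequence is one (see \cite{Zyg}). The problem of how fast the counting function
$$
\nu_\Lambda(N):=|\Lambda\cap[-N,N]|
$$
of a UC set can grow goes back to Ul'yanov \cite{Ul}. Its principal case (see \cite{Osk,KT}) is whether a UC set can have {\it power density}, that is, whether it can satisfy
\begin{equation}\label{power}
\nu_\Lambda(N)\ge N^{\varepsilon}\quad\mbox{for some $\varepsilon>0$ and all large $N$}.
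\end{equation}

UC sets that are not Sidon sets were constructed by Fig\`a-Talamanca \cite{FT} and Pedemonte \cite{Ped} from sums of lacunary sequences, and by Li, Queff\'elec and Rodr\'{\i}guez-Piazza \cite{LQR} by random selection. In all examples known to us, $\nu_\Lambda(N)$ is bounded by a power of $\log N$. On the other side, the natural candidates for \eqref{power} have been excluded one at a time. Fournier and Pigno \cite{FP} treated the primes, Oskolkov \cite{Osk} and Arkhipov and Oskolkov \cite{AO} the values of a polynomial, and Kashin and Tzafriri \cite{KT} random sets. For general UC sets it is known that they contain no parallelepipeds of large dimension \cite{FP}. This gives $\nu_\Lambda(N)=O(N^{1-\delta})$ with some $\delta>0$ depending on $\Lambda$ (see \cite{Hare}), but it rules out no exponent below $1$. To our knowledge, the question about \eqref{power} has remained open.

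The purpose of this paper is to answer it. We show that every UC set satisfies
$$
\nu_\Lambda(N)\le\exp\Big(\frac{C\log N}{(\log\log N)^{a}}\Big),\qquad N\ge3,
$$
with some $a,C>0$ depending on $\Lambda$ (Theorem~\ref{circle}). Hence \eqref{power} is impossible. The order of summation plays no role, and the estimate is deduced from a statement on characters of an arbitrary finite abelian group (Theorem~\ref{group}). We also show that UC sets can be denser than any power of the logarithm (Theorem~\ref{example}).

The work of Astashkin and Lykov \cite{AL} relates basis properties of a subsystem of the Rademacher chaos to the density of its index set. They test the basis property on the sum with unit coefficients over a finite block, exploit the set where this sum is large, and feed the resulting estimate back into the same test, improving an exponent at each round. We consider the weakest basis property, the boundedness of partial sums, and, in a similar spirit, iterate on the size of the set where the sum is large. Bounded partial sums provide many translations of this set. We prove that the translates overlap little, and that a sizeable part of their union lies in a set of the same kind for a smaller block (Proposition~\ref{step}). After enough rounds there is no room left in the group. Two tools are borrowed: the Hilbert kernel test, which is classical in this subject (cf.\ \cite{Osk,KT}), and the removal of correlations by conditioning on a random sample \cite{BRS,RT}.

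The last section contains a consequence for the Walsh system, a comparison with other classes of thin sets, and the questions left open.

\section{Preliminaries}

Logarithms are natural unless a base is shown. The symbol $\E_{u\in X}$ denotes the mean over a finite set $X$. The {\it cells} of a partition are its nonempty parts, and $\mathcal P\vee\mathcal Q$ is the common refinement of $\mathcal P$ and $\mathcal Q$.

\subsection{Basic sequences of characters}\label{basic}

Let $A=(\gamma_1,\gamma_2,\dots)$ be a finite or infinite sequence of distinct characters of a compact abelian group $G$. We regard $A$ as an ordered set and give its subsets the induced order.

\begin{defin}
The {\it basis constant} $U(A)$ is the least $K\in[1,\infty]$ such that
$$
\Big\|\sum_{i\le t}c_i\gamma_i\Big\|_\infty\le K\Big\|\sum_i c_i\gamma_i\Big\|_\infty
$$
for all $t$ and all finitely supported complex sequences $(c_i)$.
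\end{defin}

Clearly, $U(A')\le U(A)$ for $A'\subset A$. Evaluating at $0\in G$, we see that if $c_t=0$, then
\begin{equation}\label{sign}
\Big|\sum_{i<t}c_i-\sum_{i>t}c_i\Big|=\Big|2\sum_{i\le t}c_i-\sum_ic_i\Big|\le 3U(A)\Big\|\sum_i c_i\gamma_i\Big\|_\infty .
\end{equation}
By the Banach--Steinhaus theorem, $\Lambda\subset\mathbb{Z}$ is a UC set if and only if the system $(e_n)_{n\in\Lambda}$, arranged by increasing $|n|$, has a finite basis constant. Indeed, each of its partial sums differs from some $S_Nf$ by at most one term.

\begin{defin}
For a finite nonempty set $\Gamma$ of characters and $0<\lambda\le1$, put
$$
D_\Gamma(x):=\E_{\gamma\in\Gamma}\,\gamma(x),\qquad
\Lev_\lambda(\Gamma):=\{x\in G:\ |D_\Gamma(x)|\ge\lambda\}.
$$
\end{defin}
The {\it level set} $\Lev_\lambda(\Gamma)$ always contains $0$.

\subsection{The discrete Hilbert transform}

Let $B\ge8$ be an integer. For $a\in\mathbb{C}^B$ and $1\le i\le B$ set
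$$
H_ia:=\frac1{\log B}\sum_{u\ne i}\frac{a_u}{i-u}.
$$
Comparison with the harmonic series gives
\begin{equation}\label{harm}
1\le\frac1{\log B}\sum_{u\ne i}\frac1{|i-u|}\le3,\qquad\mbox{and hence}\qquad |H_ia|\le3\|a\|_\infty .
\end{equation}
Hilbert's inequality \cite[Theorem~294]{HLP} states that $\sum_i|H_ia|^2\le(\pi/\log B)^2\sum_u|a_u|^2$. Therefore, for $a\ne0$ and $\theta>0$,
\begin{equation}\label{few}
\big|\{i:\ |H_ia|\ge\theta\|a\|_\infty\}\big|\le\frac{\pi^2B}{(\theta\log B)^2}.
\end{equation}
It will be essential that the set in \eqref{few} does not change when $a$ is multiplied by a nonzero scalar, however small.

\subsection{Decorrelating partitions}

Let $G$ be finite, let $A$ be a nonempty set of its characters, and fix a nonempty set $Z\subset G$. For nonempty $\Gamma\subset A$ define
$$
\delta(\Gamma):=\max\Big\{\E_{z\in Z}\big|\E_{\gamma\in\Gamma}\,g(\gamma)\big(\gamma(z)-D_\Gamma(z)\big)\big|^2:\ \E_{\gamma\in\Gamma}|g(\gamma)|^2\le1\Big\}.
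$$
The next statement is a form of the correlation rounding lemma of \cite{BRS,RT}. We prove it in the form needed.

\begin{prop}\label{decor}
Let $\mathcal P_0,\dots,\mathcal P_{m-1}$ be partitions of $A$, let $\omega_1,\dots,\omega_m\ge0$ have sum $1$, and let $L\in\mathbb{N}$. There is a partition $\mathcal Q$ of $A$ with at most $(4L)^L$ cells such that
$$
\sum_{j=1}^m\omega_j\,\E_{\gamma\in A}\,\delta\big(\Gamma_{j-1}(\gamma)\big)\le\frac2{\sqrt L},
$$
where $\Gamma_j(\gamma)$ is the cell of $\mathcal P_j\vee\mathcal Q$ containing $\gamma$.
\end{prop}

\begin{proof}
Consider $\varphi_z(\gamma):=\gamma(z)$ as a function on $A$ with the uniform measure. Cut the unit circle into $4L$ equal arcs, and let $\psi_z(\gamma)$ be the midpoint of the arc containing $\gamma(z)$. Then $|\varphi_z-\psi_z|\le1/L$. Let $z,z_1,\dots,z_L$ be independent uniform points of $Z$, and let $\mathcal Q_s$ be the partition generated by $\psi_{z_1},\dots,\psi_{z_s}$. The numbers
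$$
V_s:=\sum_{j}\omega_j\,\E\,\big\|\E(\varphi_z\mid\mathcal P_{j-1}\vee\mathcal Q_s)\big\|_2^2,\qquad 0\le s\le L,
$$
lie in $[0,1]$. So $V_{s+1}-V_s\le1/L$ for some $s<L$.

Choose $j$ with probability $\omega_j$, and then a cell $\Gamma$ of $\mathcal P_{j-1}\vee\mathcal Q_s$ with probability $|\Gamma|/|A|$. In $L_2(\Gamma)$ put $h_z:=\varphi_z-D_\Gamma(z)$, so that $\|h_z\|_2\le1$ and $h_z$ has mean zero. By orthogonality, $V_{s+1}-V_s$ is the mean value of $\|\E(h_z\mid\mathcal Q_{s+1})\|^2_{L_2(\Gamma)}$. Since $\psi_{z_{s+1}}$ is unimodular and $\mathcal Q_{s+1}$-measurable,
$$
|\langle h_z,h_{z_{s+1}}\rangle|=|\langle h_z,\varphi_{z_{s+1}}\rangle|\le\|\E(h_z\mid\mathcal Q_{s+1})\|_{L_2(\Gamma)}+1/L .
$$
Hence the mean value of $|\langle h_z,h_{z_{s+1}}\rangle|^2$ is at most $4/L$.

Now $\delta(\Gamma)$ is the norm of the positive operator $g\mapsto\E_{z\in Z}\langle g,h_z\rangle h_z$ on $L_2(\Gamma)$. The square of its Hilbert--Schmidt norm is $\E_{z,z'\in Z}|\langle h_z,h_{z'}\rangle|^2$. Thus the mean value of $\delta(\Gamma)$ is at most $2/\sqrt L$, and we can take $\mathcal Q=\mathcal Q_s$ for a suitable choice of $z_1,\dots,z_s$.
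\end{proof}

\section{Main results}

We begin with finite groups.

\begin{theorem}\label{group}
For every $K\in\mathbb{N}$ there is a constant $C_K$ with the following property. If $G$ is a finite abelian group, $|G|\ge3$, and $A$ is an ordered set of its characters with $U(A)\le K$, then
$$
\log|A|\le\frac{C_K\log|G|}{(\log\log|G|)^{1/(192K)}}.
$$
\end{theorem}

Fix $K$, put
$$
\tau:=\frac1{12K},\qquad R:=192K=\frac{16}{\tau},
$$
and fix an integer $B\ge8$ so large that
\begin{equation}\label{defp}
p:=\frac{16\pi^2}{(\tau\log B)^2}\le\frac{\tau}{8e^2}.
\end{equation}
The theorem will be obtained by iterating the following assertion. Its point is that the gain in the size of the level set contains a free parameter $\rho$, while the loss in the size of $A$ does not.

\begin{prop}\label{step}
There is $C_0$, depending only on $K$, for which the following holds. Let $A$ be an ordered set of characters of a finite abelian group $G$ with $U(A)\le K$. Let $0<\lambda\le1$, and let $\rho\ge2$ and $d\ge C_0\lambda^{-8}$ be integers such that $|A|\ge B^{2d\rho^{R-1}}$. Then there are an integer $h\ge d$ and a set $A'\subset A$ with
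$$
|A'|\ge B^{-4h}|A|\qquad\mbox{and}\qquad
|\Lev_{\tau\lambda/24}(A')|\ge e^{\tau\rho h/16}\,B^{-4h}\,|\Lev_\lambda(A)|.
$$
\end{prop}

\begin{proof}
Put $Z:=\Lev_\lambda(A)$, $L:=\lceil10^{12}B^4(\tau\lambda)^{-6}\rceil$ and $q:=(4L)^L$. Then $\log q\le C_1\lambda^{-7}$, where $C_1$ depends only on $K$. So we can choose $C_0$ in such a way that $d\ge C_0\lambda^{-8}$ implies
\begin{equation}\label{large}
q\le B^d,\qquad \frac{16R}{\lambda}\le B^d,\qquad \frac{4B^2\log q}{d}+2B^{-d}\le\frac{\lambda}{16}.
\end{equation}

{\it Step 1. Levels and cells.} Set $d_0:=0$, $d_k:=d\rho^{k-1}$ for $1\le k\le R$, and $m:=d_R$. We call the integers $1,\dots,m$ {\it levels} and divide them into the windows $W_k:=\{d_{k-1}+1,\dots,d_k\}$. Give the level $j\in W_k$ the weight $\omega_j:=1/(R|W_k|)$, and write $\omega(J)$ for the total weight of a set $J$ of levels. The weights have sum $1$, and $\omega_j\le1/d$.

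Delete fewer than $B^m$ elements of $A$ to obtain a set $A_0$ whose size is divisible by $B^m$. The deleted proportion is at most $B^{-m}\le\lambda/2$. Hence $|A_0|\ge|A|/2$ and
\begin{equation}\label{root}
|D_{A_0}(z)|\ge\lambda/2,\qquad z\in Z.
\end{equation}
Split $A_0$ into $B$ consecutive blocks of equal size, split each of them in the same way, and so on. For $0\le j\le m$, let $\mathcal P_j$ be the resulting partition into $B^j$ blocks. Let $i_j(\gamma)\in\{1,\dots,B\}$ be the position of the $\mathcal P_j$-block of $\gamma$ inside its $\mathcal P_{j-1}$-block. For $\gamma$ uniform in $A_0$, the digits $i_1,\dots,i_m$ are independent and uniform.

Apply Proposition~\ref{decor} to $A_0$, $Z$ and these partitions and weights. We obtain a partition $\mathcal Q$ with at most $q$ cells. As before, $\Gamma_j(\gamma)$ is the cell of $\mathcal P_j\vee\mathcal Q$ containing $\gamma$. A cell $\Gamma$ of $\mathcal P_{j-1}\vee\mathcal Q$ is divided by the value of $i_j$ into its {\it children} $\Gamma^1,\dots,\Gamma^B$, some of which may be empty. Call the level $j$ {\it regular for $\gamma$} if $\Gamma=\Gamma_{j-1}(\gamma)$ satisfies
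\begin{equation}\label{regular}
\min_u|\Gamma^u|\ge\frac{|\Gamma|}{2B}\qquad\mbox{and}\qquad|\Gamma|\ge B^{1-j-2d}|A_0|.
\end{equation}

Most levels are regular. There are at most $qB^{j-1}$ cells $\Gamma$, so for each $j$ the second condition fails with probability at most $qB^{-2d}\le B^{-d}$. For the first condition we use the chain rule for the Shannon entropy $\mathbf H$:
$$
\sum_{j=1}^m\big(\log B-\mathbf H(i_j\mid i_1,\dots,i_{j-1},\mathcal Q)\big)
=m\log B-\mathbf H(i_1,\dots,i_m\mid\mathcal Q)\le\log q .
$$
The $j$th term is the mean relative entropy of the distribution $(|\Gamma^u|/|\Gamma|)_u$ with respect to the uniform one. If the first condition fails, these distributions are at total variation distance at least $1/(2B)$. By Pinsker's inequality, the relative entropy is then at least $1/(2B^2)$. So the expected number of levels at which the first condition fails is at most $2B^2\log q$. The expected weight of the irregular levels is therefore at most $2B^2d^{-1}\log q+B^{-d}$. By \eqref{large} and Markov's inequality, the property
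\begin{equation}\label{good1}
\omega\{j:\ j\mbox{ is regular for }\gamma\}\ge1/2
\end{equation}
holds for all $\gamma\in A_0$ outside a proportion $\lambda/16$.

{\it Step 2. Choice of the translations.} If $j$ is regular for $\gamma$ and $\Gamma=\Gamma_{j-1}(\gamma)$, put
$$
a^j(x):=\big(D_{\Gamma^1}(x),\dots,D_{\Gamma^B}(x)\big)\in\mathbb{C}^B,\qquad f_j(x):=H_{i_j(\gamma)}a^j(x).
$$
Both depend on $\gamma$. The function $f_j$ is a linear combination of characters from $A_0$. Its coefficients are nonnegative before $\gamma$, zero at $\gamma$, and nonpositive after $\gamma$. By \eqref{harm}, their moduli have sum at least $1$, and $|f_j|\le3$.

Suppose that $\gamma$ satisfies \eqref{good1}. Apply \eqref{sign} to $\sum\omega_jf_j$, where the sum is over the regular levels. We find a point $x_\gamma\in G$ with
$$
\sum_{j\ {\rm regular}}\omega_j|f_j(x_\gamma)|\ge\frac1{6K}=2\tau .
$$
Since $|f_j|\le3$, it follows that
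\begin{equation}\label{jumps}
\omega\{j:\ j\mbox{ is regular for $\gamma$ and }|f_j(x_\gamma)|\ge\tau\}\ge\tau/3 .
\end{equation}
For the remaining $\gamma$ put $x_\gamma=0$.

{\it Step 3. Adding a point of $Z$.} Let $j$ be regular for $\gamma$, and let $\Gamma=\Gamma_{j-1}(\gamma)$. For $1\le u\le B$, define $g$ on $\Gamma$ by $g(\gamma')=\gamma'(x_\gamma)|\Gamma|/|\Gamma^u|$ for $\gamma'\in\Gamma^u$, and $g=0$ elsewhere. Then $\E_{\gamma'\in\Gamma}|g(\gamma')|^2\le2B$. As characters are multiplicative,
$$
\E_{\gamma'\in\Gamma}\,g(\gamma')\big(\gamma'(z)-D_\Gamma(z)\big)=D_{\Gamma^u}(x_\gamma+z)-D_\Gamma(z)D_{\Gamma^u}(x_\gamma).
$$
Summing over $u$, we obtain
$$
\E_{z\in Z}\big\|a^j(x_\gamma+z)-D_\Gamma(z)\,a^j(x_\gamma)\big\|_\infty^2\le2B^2\delta(\Gamma).
$$
Call a regular level $j$ {\it noisy for $(\gamma,z)$} if the norm on the left exceeds $\tau\lambda/24$. By Proposition~\ref{decor}, the mean weight of the noisy levels over $(\gamma,z)\in A_0\times Z$ is at most $4B^2(24/(\tau\lambda))^2L^{-1/2}$. By the choice of $L$ and Markov's inequality, the property
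\begin{equation}\label{good2}
\omega\{j:\ j\mbox{ is noisy for }(\gamma,z)\}\le\tau/12
\end{equation}
holds for all pairs outside a proportion $\lambda/16$.

Next fix $z\in Z$. The functions $\gamma\mapsto D_{\Gamma_j(\gamma)}(z)$, $0\le j\le m$, form a martingale bounded by $1$, with mean $D_{A_0}(z)$. Stop it when its modulus first falls below $\lambda/4$. The stopped martingale has the same mean, so \eqref{root} shows that
\begin{equation}\label{good3}
|D_{\Gamma_j(\gamma)}(z)|\ge\lambda/4\qquad\mbox{for all }0\le j\le m
\end{equation}
for a proportion at least $\lambda/4$ of the $\gamma\in A_0$. Consequently, a proportion at least $\lambda/8$ of the pairs $(\gamma,z)$ satisfy \eqref{good1}, \eqref{good2} and \eqref{good3} together.

Take such a pair and put $y:=x_\gamma+z$. Let $J$ be the set of those levels in \eqref{jumps} that are not noisy, so that $\omega(J)\ge\tau/4$. For $j\in J$ write $\alpha:=|D_{\Gamma_{j-1}(\gamma)}(z)|\ge\lambda/4$. The vector $a^j(y)$ is within $\tau\alpha/6$ of $D_{\Gamma_{j-1}(\gamma)}(z)a^j(x_\gamma)$ in the maximum norm. Hence $\|a^j(y)\|_\infty\le2\alpha$ and, by \eqref{harm}, $|H_{i_j(\gamma)}a^j(y)|\ge\tau\alpha/2$. Using \eqref{harm} once more, we arrive at
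\begin{equation}\label{visible}
|H_{i_j(\gamma)}a^j(y)|\ge\frac\tau4\|a^j(y)\|_\infty\quad\mbox{and}\quad\|a^j(y)\|_\infty\ge\frac{\tau\lambda}{24},\qquad j\in J.
\end{equation}

The ratios $|J\cap W_k|/|W_k|$ have sum $R\,\omega(J)\ge4$. At least two of them are $\ge\tau/8$, since otherwise the sum would be at most $1+R\tau/8=3$. Thus for some $k\ge2$
\begin{equation}\label{twowin}
|J\cap W_k|\ge\tau|W_k|/8\qquad\mbox{and}\qquad J\cap[1,d_{k-1}]\ne\varnothing .
\end{equation}
Choose one $k$ that serves for a set $\mathcal G$ of at least $\lambda|A_0||Z|/(8R)$ of these pairs, and put $h:=d_{k-1}$. Then $h\ge d$ and $|W_k|=(\rho-1)h\ge\rho h/2$.

{\it Step 4. Counting.} We claim that each $y\in G$ equals $x_\gamma+z$ for at most $q\,e^{-\tau\rho h/16}|A_0|$ pairs $(\gamma,z)\in\mathcal G$. Since $y$ and $\gamma$ determine $z$, it is enough to count the $\gamma$.

Fix $y$ and a cell $Q$ of $\mathcal Q$. To each block $P$ of $\mathcal P_{j-1}$ we attach a set $I(P)$ of digits. If all children of $\Gamma=P\cap Q$ are nonempty and the vector $a=(D_{\Gamma^u}(y))_u$ is nonzero, put
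$$
I(P):=\{i:\ |H_ia|\ge\tfrac\tau4\|a\|_\infty\}.
$$
Otherwise let $I(P)$ be empty. By \eqref{few}, $|I(P)|\le pB$.

For any $\gamma\in A_0$, call $j$ {\it marked} if $i_j(\gamma)\in I(P)$, where $P$ is the $\mathcal P_{j-1}$-block of $\gamma$. For uniform $\gamma$, this event has probability at most $p$ conditionally on the earlier digits. Put $s:=\lceil\tau|W_k|/8\rceil$. By \eqref{defp}, the proportion of $\gamma\in A_0$ with at least $s$ marked levels in $W_k$ is at most
$$
\binom{|W_k|}{s}p^s\le\Big(\frac{8ep}{\tau}\Big)^s\le e^{-s}\le e^{-\tau\rho h/16}.
$$
If $(\gamma,z)\in\mathcal G$, $\gamma\in Q$ and $x_\gamma+z=y$, then $\gamma$ has at least $s$ such levels, by \eqref{visible} and \eqref{twowin}. Summation over $Q$ proves the claim.

It follows that the sums $x_\gamma+z$, $(\gamma,z)\in\mathcal G$, take at least
$$
\frac{\lambda}{8Rq}\,e^{\tau\rho h/16}\,|Z|
$$
distinct values. By the second parts of \eqref{visible} and \eqref{twowin}, each value lies in $\Lev_{\tau\lambda/24}(A')$, where $A'$ is a child of a cell satisfying \eqref{regular} for some $j\le h$. Every such child has
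$$
|A'|\ge\tfrac12B^{-j-2d}|A_0|\ge B^{-4h}|A|,
$$
and there are at most $2qB^h$ of them. So for one of them
$$
|\Lev_{\tau\lambda/24}(A')|\ge\frac{\lambda}{16Rq^2B^h}\,e^{\tau\rho h/16}|Z|\ge B^{-4h}e^{\tau\rho h/16}|Z|,
$$
where the last inequality comes from \eqref{large}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{group}]
Put $\ell:=\log_B|A|$. We may assume that $\ell$ is large in terms of $K$. Define
$$
\eta:=\frac1{16\log(24/\tau)},\qquad\rho:=\big\lfloor(\eta\log\ell)^{1/R}\big\rfloor,\qquad d:=\Big\lfloor\frac{\ell}{4\rho^{R-1}}\Big\rfloor,\qquad\lambda_s:=\Big(\frac{\tau}{24}\Big)^s .
$$
For large $\ell$ we have $\tau\rho\ge128\log B$ and $d\ge\ell/(8\rho^{R-1})\ge C_0\sqrt\ell$.

We construct sets $A=A^{(0)}\supset A^{(1)}\supset\cdots$ and numbers $T_s\ge sd$ such that
\begin{equation}\label{iter}
|A^{(s)}|\ge B^{\ell-4T_s},\qquad|\Lev_{\lambda_s}(A^{(s)})|\ge e^{\tau\rho T_s/32}.
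\end{equation}
For $s=0$ take $T_0=0$. Suppose that $A^{(s)}$ has been constructed and $T_s<\ell/8$. Then
$$
|A^{(s)}|\ge B^{\ell/2}\ge B^{2d\rho^{R-1}}.
$$
Moreover, $s<\ell/(8d)\le\rho^{R-1}\le\eta\log\ell$, whence $C_0\lambda_s^{-8}\le C_0\sqrt\ell\le d$. So Proposition~\ref{step} applies to $A^{(s)}$ and $\lambda_s$. It gives $h\ge d$ and a set $A^{(s+1)}$ satisfying \eqref{iter} with $T_{s+1}=T_s+h$, because $4\log B\le\tau\rho/32$.

Eventually $T_s\ge\ell/8$, and then \eqref{iter} yields $\log|G|\ge\tau\rho\ell/256$. In other words,
$$
\log|G|\ge c_K\log|A|\,(\log\log|A|)^{1/R}
$$
with some $c_K>0$. If $\log|A|\ge\sqrt{\log|G|}$, then $\log\log|A|\ge\frac12\log\log|G|$, and the theorem follows. In the opposite case it is obvious.
\end{proof}

We now pass to the circle.

\begin{theorem}\label{circle}
Let $\Lambda=\{n_1,n_2,\dots\}$ be a set of integers, enumerated in any order, and let the basis constant of $(e_{n_k})$ be at most $K\in\mathbb{N}$. Then
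$$
\nu_\Lambda(N)\le\exp\Big(\frac{C'_K\log N}{(\log\log N)^{1/(384K)}}\Big),\qquad N\ge3,
$$
where $C'_K$ depends only on $K$. In particular, every UC set satisfies $\nu_\Lambda(N)=O(N^\varepsilon)$ for each $\varepsilon>0$.
\end{theorem}

\begin{proof}
Let $G$ be the subgroup of $\T$ of order $7N$. The functions $e_n$, $|n|\le N$, restrict to distinct characters of $G$. If $f$ is a trigonometric polynomial of degree at most $N$, then $\|f'\|_\infty\le2\pi N\|f\|_\infty$ by Bernstein's inequality. Every point of $\T$ is within $1/(14N)$ of $G$, so $\|f\|_\infty\le2\max_G|f|$. Hence the characters $e_{n_k}$, $|n_k|\le N$, have basis constant at most $2K$ on $G$, and Theorem~\ref{group} applies.
\end{proof}

By translation invariance, the functional $f\mapsto\sum_{k\le t}\hat f(n_k)$ on $C_\Lambda$ has the same norm as the corresponding partial sum operator. The same is true of $f\mapsto S_Nf(0)$. Thus the Banach--Steinhaus theorem gives the following.

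\begin{cor}
Suppose that $\nu_\Lambda(N)\ge N^\varepsilon$ for some $\varepsilon>0$ and infinitely many $N$. Then some $f\in C_\Lambda$ has $\sup_N|S_Nf(0)|=\infty$. Moreover, for each enumeration $(n_k)$ of $\Lambda$, there is $f\in C_\Lambda$ for which the series $\sum_k\hat f(n_k)e_{n_k}$ diverges unboundedly at $0$.
\end{cor}

The next theorem shows that the bound in Theorem~\ref{circle} cannot be lowered to a power of $\log N$. The first part of its proof is the known fact that the triangular $0$--$1$ matrix of order $M$ has approximate rank $O(\log^3M)$ (see \cite{ALSV}).

\begin{theorem}\label{example}
There are $c>0$ and a UC set $\Lambda\subset\mathbb{N}$ such that, for all large $N$,
$$
\nu_\Lambda(N)\ge\exp\Big(c\Big(\frac{\log N}{\log\log N}\Big)^{1/3}\Big).
$$
\end{theorem}

\begin{proof}
Fix $m\in\mathbb{N}$ and put $M:=2^m$, $L:=96m^2$, $k:=mL$. For $0\le i<M$ and $0\le j<m$, let $I_j(i)$ be the dyadic interval of length $2^j$ containing $i$. For $1\le t<M$, the interval $[0,t)$ is a disjoint union of dyadic intervals $J_j(t)$ of length $2^j$, where $j$ runs over a set $T(t)\subset\{0,\dots,m-1\}$. Take independent random signs $\varepsilon_{I,l}$, indexed by dyadic intervals $I$ and by $1\le l\le L$. Define $u_i\in\{\pm1\}^k$ and $\xi_t\in\mathbb{R}^k$ by
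$$
u_i(j,l):=\varepsilon_{I_j(i),l},\qquad
\xi_t(j,l):=\begin{cases}L^{-1}\varepsilon_{J_j(t),l},&j\in T(t),\\ 0,&j\notin T(t).\end{cases}
$$
Let $\chi_t(i)$ be $1$ for $i<t$ and $0$ otherwise. Then $L(\langle\xi_t,u_i\rangle-\chi_t(i))$ is a sum of at most $mL$ independent signs. By Hoeffding's inequality, its modulus exceeds $L/4$ with probability at most $2e^{-L/(32m)}=2e^{-3m}<M^{-2}$. So the signs can be fixed in such a way that
\begin{equation}\label{approx}
|\langle\xi_t,u_i\rangle-\chi_t(i)|\le1/4\qquad\mbox{for all }i,t.
\end{equation}

Renumber the coordinates by $r=1,\dots,k$, put $b:=16k$, $N_m:=Mb^k$, and let
$$
n_i:=(M+1+i)\,b^k+\sum_{r=1}^ku_i(r)\,b^{r-1},\qquad0\le i<M .
$$
These integers increase with $i$ and form a set $\Lambda_m\subset(N_m,3N_m)$. Choose $y_t=\sum_{r=1}^kv_rb^{-r}$, where $v_r\in\{0,\dots,b-1\}$ is the first digit in base $b$ of the fractional part of $\xi_t(r)/2$. Then $b^ky_t$ is an integer, and $b^{r-1}y_t$ is within $1/b$ of $\xi_t(r)/2$ modulo $1$. By \eqref{approx}, $n_iy_t$ is within $k/b+1/8=3/16$ of $\chi_t(i)/2$ modulo $1$.

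Fix a smooth function $\phi$ on $\T$ that equals $0$ on $[-3/16,3/16]$ and $1$ on $[5/16,11/16]$. Then $\phi(n_iy_t)=\chi_t(i)$. Hence, for $f=\sum_ic_ie_{n_i}$,
$$
\sum_{i<t}c_ie_{n_i}(x)=\sum_{s\in\mathbb{Z}}\hat\phi(s)f(x+sy_t).
$$
So the basis constant of $\Lambda_m$ is at most $C:=\sum_s|\hat\phi(s)|$, which does not depend on $m$.

Put $\Lambda:=\bigcup_m\Lambda_m$. Since $N_{m+1}\ge6N_m$, convolution with a de la Vall\'ee Poussin kernel projects $C_\Lambda$ onto the first $m$ blocks with norm at most $3$. The projection onto a single block then has norm at most $6$. Therefore the basis constant of $\Lambda$ is at most $3+6C$, and $\Lambda$ is a UC set. Finally, $\nu_\Lambda(N)\ge2^m$ for $3N_m\le N<3N_{m+1}$, and $\log N_{m+1}=O(m^3\log(m+1))$. This gives the stated bound.
\end{proof}

\section{Concluding remarks}

\subsection{Subsystems of the Walsh system}

The products of the first $n$ Rademacher functions $r_1,\dots,r_n$ can be identified with the characters of the group $\{\pm1\}^n$. Thus Theorem~\ref{group} contains the following statement.

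\begin{cor}
Let $n\ge2$ and $K\in\mathbb{N}$. If $M$ distinct products of the functions $r_1,\dots,r_n$ have, in some order, basis constant at most $K$ in $L_\infty[0,1]$, then
$$
\log M\le C''_K\,n\,(\log n)^{-1/(192K)},
$$
where $C''_K$ depends only on $K$.
\end{cor}

The Rademacher chaos of a fixed order is a basic sequence when arranged lexicographically (see \cite[\S\,2.3]{AL}), and it has polynomially many elements in this range. The corollary shows that no choice of products and no ordering gives exponentially many with a bounded constant.

\subsection{Other thin sets and open questions}

A set $\Lambda\subset\mathbb{Z}$ is $p$-Sidon, $1\le p<2$, if $\hat f\in\ell_p$ for all $f\in C_\Lambda$. Such a set satisfies $\nu_\Lambda(N)=O((\log N)^{p/(2-p)})$; see \cite[Proposition~1.6]{LQR}. Hence the UC set of Theorem~\ref{example} is not $p$-Sidon for any $p<2$.

It is asked in \cite{LQR} whether every UC set is a $\Lambda(q)$-set for some $q>1$. For $q>2$, a $\Lambda(q)$-set satisfies $\nu_\Lambda(N)=O(N^{2/q})$ \cite{Rud}. By Theorem~\ref{circle}, UC sets meet this necessary condition for every $q$, but we do not settle the question itself. Nor do we determine the largest possible growth of $\log\nu_\Lambda(N)$ for a UC set. Our results place it between $(\log N)^{1/3-o(1)}$ and $o(\log N)$.

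\end{document}
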